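\documentclass[10pt,a4paper,leqno]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1. -}\ }
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\title{The global Galois group of fuchsian $q$-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\hrule\bigskip
\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
\emph{Nous d\'eterminons le groupe de Galois des syst\`emes aux
$q$-diff\'erences fuchsiens dont les singularit\'es sont port\'ees par des
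$q$-spirales fix\'ees. Il ne d\'epend que du nombre de ces spirales. Nous
obtenons aussi la forme optimale du th\'eor\`eme de densit\'e de Sauloy et la
solution du probl\`eme inverse \`a singularit\'es prescrites. D\`es qu'une
spirale singuli\`ere est permise, ces r\'esultats s'\'etendent aux syst\`emes
irr\'eguliers.}
\end{abstract}
\bigskip\hrule\bigskip
\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We determine the Galois group of the category of fuchsian $q$-difference systems
with singularities on prescribed $q$-spirals. Its unipotent radical is free, and
its reductive quotient has an explicit presentation with one relation for each
spiral. It depends only on the number of spirals. We also obtain the optimal form
of Sauloy's density theorem and solve the inverse problem with prescribed
singularities. Provided one singular spiral is allowed, the results extend to
irregular systems with arbitrary slopes. In particular, they give the absolute
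$q$-difference Galois group of $\C(z)$.
\end{abstract}
\bigskip\hrule\bigskip

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Fuchsian systems with prescribed singularities}

Fix $q\in\C$ with $|q|>1$, and put $\sigma_qf(z)=f(qz)$ and $E=\C^*/q^{\Z}$.
Apart from $0$ and $\infty$, the singularities of a system
$$\sigma_qX=AX,\qquad A\in GL_n(\C(z)),$$
are the poles of $A$ and of $A^{-1}$. Gauge transformations move them along
$q$-spirals, so it is their image in $E$ that one can prescribe. For $S\subset E$,
let $\mathcal{E}_S$ be the category of systems rationally equivalent to one whose
singularities in $\C^*$ lie above $S$. Let $\mathcal{E}_{f,S}$ be the full
subcategory of those which are fuchsian at $0$ and $\infty$. It is a neutral
tannakian category over $\C$, and we write $\Pi_S$ for its Galois group. The
choice $S=E$ gives all fuchsian systems.

For fuchsian differential equations, the corresponding group is the proalgebraic
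hull of a free group, by the Riemann-Hilbert correspondence. Our purpose is to
compute $\Pi_S$.

\subsection{The density theorem and the abelian case}

Etingof \cite{Et} proved that the Galois group of a \emph{regular} system (one
that is trivial at $0$ and $\infty$) is generated by the ratios of values of
Birkhoff's connection matrix. Van der Put and Singer \cite{PS} developed a
Picard-Vessiot theory for general systems. Sauloy \cite{Sa}, whose framework we
use, computed the local groups $G^{(0)}$ and $G^{(\infty)}$ and obtained two
global results for finite $S$.
\begin{enumerate}
\item The local groupoids, together with the paths $\Gamma_a$ given by the
connection matrix at \emph{all} non singular points $a$, generate a Zariski-dense
subgroupoid (\cite{Sa}, 3.1.2.3).
\item The Galois group of the \emph{regular abelian} systems is an explicit
product of a torus and a pro-vector group (\cite{Sa}, 3.3.2.3).
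\end{enumerate}
He asked how to reduce this uncountable set of generators and how to find the
relations. Ramis, Sauloy and Zhang \cite{RSZ} record the non abelian global case
as an open problem.

Ramis and Sauloy \cite{RS} later described the \emph{local} irregular group for
integral slopes, by means of a freeness theorem. They also realised all connected
reductive groups by rational systems, and proposed to study the inverse problem
with few singularities, in the spirit of Abhyankar's conjecture. For the inverse
problem without control of the singularities, see \cite{Et} and \cite{PS},
chapter 12. For the shift $z\mapsto z+1$, it has just been solved by Feng
\cite{Fe}. The absolute \emph{differential} Galois group of $\C(z)$ was determined
in \cite{BHHW}. We know of no earlier description of $\Pi_S$ for
$S\neq\emptyset$, or of its regular quotient.

\subsection{The structure theorem}

For an abelian group $\Lambda$, let $D(\Lambda)=Hom(\Lambda,\C^*)$ be the
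diagonalisable group with character group $\Lambda$. The local groups are
isomorphic to $L\times\Ga$, where
$$L=D(E),\qquad \Delta=\pi_0(L)\simeq\hat{\Z}^2.$$
One has $\Pi_\emptyset=L\times\Ga$, and \emph{we assume from now on that
$S\neq\emptyset$}. Let $\cc$ be the cardinal of the continuum. Our model of
$\Pi_S$ has three ingredients.
\begin{enumerate}
\item Let $\cD_S$ be the group of families $(d_p)_{p\in S}$ of locally constant
functions $\Delta\to\Z$, almost all zero, such that $\sum_p\int_\Delta d_p=0$ for
the Haar measure. The group $L$ acts on it by translations.
\item Call \emph{$L$-simple} an adjoint semi-simple group $H\neq1$ with an
algebraic action of $L$ which is transitive on the simple factors. We identify
$\pi_1(H)$ with the centre of the universal covering $\tilde H$. Let
$\mathcal{J}_S$ be the set of isomorphism classes of pairs $(H,\mu)$, where $H$ is
$L$-simple and $\mu=(\mu_p)_{p\in S}$ is a finitely supported family in $\pi_1(H)$.
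\item For a proreductive group $R$ and a cardinal $\kappa$, let $\cU(R,\kappa)$ be
the free prounipotent group on $W=\prod_VV^\kappa$, where $V$ runs through the
irreducible representations of $R$. Its morphisms to a unipotent group $U$ are the
continuous linear maps $W\to Lie(U)$. The group $R$ acts on it.
\end{enumerate}
Form the product
$$\tilde N_S=D(\cD_S\otimes\Q)\times\prod_{(H,\mu)\in\mathcal{J}_S}\tilde H^{\cc}.$$
For $p\in S$, let $z_p$ be the central element whose first component is
$d\mapsto e^{2i\pi d_p(1)}$ and whose component in each copy of $\tilde H$ is
$\mu_p$. Define $R_S$ as the quotient of $\tilde N_S\rtimes L$ by the closed normal
subgroup generated by the $z_p$.

\head{3.3.2 Theorem: the global Galois group}
\emph{For every non empty $S\subset E$,}
$$\Pi_S\simeq\cU(R_S,\kappa)\rtimes R_S,\qquad\kappa=\max(\aleph_0,|S|).$$

Thus $\Pi_S$ depends neither on $q$ nor on the position of the singularities. It
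depends only on $|S|$, and it determines $|S|$ (corollary 3.3.3). The isomorphism
is not canonical: it involves the choice of a Levi subgroup, of a labelling of the
simple factors and of free generators.

\subsection{Contents of this paper}

Chapter 1 translates morphisms from $\Pi_S$ to algebraic groups into the language
of principal bundles on $E$. Chapter 2 is local at the points of $S$. We attach to
a singularity an \emph{index}, which lies in a topological fundamental group, and
we show that, for semi-simple groups, a singularity of index zero can be removed.
The indices give the relations $z_p$.

Chapter 3 opens with the optimal form of the density theorem. Take $S$ finite,
$Y\subset E-S$ and $b\in Y$. The local groupoids and the paths $\Gamma_a$, $a\in Y$,
generate a groupoid. Its vertex group $\Pi(Y)\subset\Pi_S$ is generated by
$G^{(0)}$, by $\Gamma_b^{-1}G^{(\infty)}\Gamma_b$ and by the loops
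$\gamma_a=\Gamma_b^{-1}\Gamma_a$.

\head{3.1.1 Theorem}
\emph{(i) $\Pi(Y)$ is the free product of $G^{(0)}$, $G^{(\infty)}$ and the free
group on the $\gamma_a$, $a\in Y-\{b\}$. (ii) It is Zariski-dense in $\Pi_S$ if and
only if $Y$ is infinite. (iii) For a single system with Galois group $G$, some set
of $\dim G+1$ paths suffices, and this bound is optimal.}

\medskip
The structure theorem is proved in 3.2 and 3.3. In 3.4, we solve the inverse
problem.

\head{3.4.1 Theorem}
\emph{A linear algebraic group $G$ is the Galois group of an object of
$\mathcal{E}_{f,S}$ if and only if: (a) $G$ contains two commuting elements whose
classes generate $\pi_0(G)$; (b) each non trivial character of $\pi_0(G)$ has
multiplicity at most $|S|$ in $X^*(G^\circ)\otimes\C$.}

\medskip
Condition (a) does not involve $S$. It belongs to the unrestricted problem studied
in \cite{PS}, chapter 12; what is new is the exact dependence on $S$.

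In chapter 4, we compute the Galois group of regular systems, which removes the
word ``abelian'' from \cite{Sa}, 3.3.2.3. We then extend the three theorems to
$\mathcal{E}_S$, which removes the word ``fuchsian''. Irregular systems with
$S=\emptyset$ are the one case that our method does not cover.

\subsection*{General facts and conventions}

Algebraic groups are linear and complex. Proalgebraic groups are identified with
their groups of complex points. We write $G^\circ$, $\pi_0(G)$ and $X^*(G)$ for the
identity component, the group of components and the group of characters.
Semi-simple groups are connected, but reductive groups need not be.

If $N$ is a connected algebraic group, $\pi_1(N)$ is its topological fundamental
group. Its subgroups of finite index correspond to the isogenies from connected
groups onto $N$. For a torus, it is the lattice of cocharacters. If $N$ is
reductive with maximal torus $T$, then $\pi_1(T)\to\pi_1(N)$ is onto, and the map
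$N\to N^{ab}\times N^{ad}$ to the abelian and adjoint quotients is an isogeny.

Besides Tannaka duality \cite{DM}, we use the following facts.
\begin{itemize}
\item A proalgebraic group is the semi-direct product of its prounipotent radical
by a proreductive subgroup \cite{HM}. A torsor over $\C$ under a proalgebraic group
has a point \cite{Wi}.
\item A prounipotent group $U$ with $H^2(U,\C)=0$ is free \cite{LM}.
\item Principal $G$-bundles are the same as exact tensor functors from $Rep(G)$ to
vector bundles. On $E$, holomorphic bundles are algebraic and meromorphic maps
between them are rational. A vector bundle on $E$ is semi-stable (resp. polystable)
if and only if its pullback to a finite covering is so (\cite{HL}, 3.2).
\item Over the function field of a complex curve, every torsor under a connected
linear algebraic group is trivial and every semi-simple group is quasi-split (Tsen
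and Steinberg, see \cite{St}).
\end{itemize}

\section{Preliminary results}

\subsection{Connection triples and principal bundles}

\subsubsection*{1.1.1~~~The local groups}

Fix $o\in E$. Each of the two local categories of fuchsian systems is equivalent to
the category of flat vector bundles on $E$ (\cite{Sa}, 2.3.2.1). These are the
semi-stable bundles of degree $0$. For the fibre functor at $o$, the groups
$G^{(0)}$ and $G^{(\infty)}$ are both $L\times\Ga$ (\cite{Sa}, 2.2.2.2). The
characters of $L$ correspond to the line bundles of degree $0$.

The functors from local objects to vector bundles define principal bundles
$\cP^{(0)}$ and $\cP^{(\infty)}$ under $G^{(0)}$ and $G^{(\infty)}$. They are
\emph{pointed}, that is, equipped with a point above $o$. We isolate three
properties.
\begin{itemize}
\item[(L1)] Both local groups are extensions of the proreductive group $L$ by
prounipotent groups, and $\cP^{(0)},\cP^{(\infty)}$ induce the same pointed
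$L$-bundle $\cP$. We fix a Levi subgroup $L\subset G^{(0)}$.
\item[(L2)] $L^\circ$ is central in $L$ and has the form $D(\Lambda)$, with
$\Lambda$ a $\Q$-vector space. The quotient $\cP/L^\circ$ is the universal profinite
covering of $E$, with group $\Delta$.
\item[(L3)] The functors $H^1(G^{(0)},-)$ and $H^1(G^{(\infty)},-)$ on finite
dimensional representations are right exact and take finite dimensional values.
\end{itemize}
Indeed, $\Lambda=E/E_{tors}$, and $\cP/L^\circ$ is the limit of the coverings
defined by the torsion line bundles. Moreover, $H^1(L\times\Ga,V)$ is the cokernel
on $V^L$ of a generator of $Lie(\Ga)$.

Outside of 2.2.1 (ii), 3.3.3 and 3.4.1, chapters 1 to 3 use nothing about the local
groups beyond (L1)--(L3). This will matter in 4.2.

\subsubsection*{1.1.2~~~Morphisms to an algebraic group}

By \cite{Sa}, 3.1.1.3 and 3.1.1.4, $\mathcal{E}_{f,S}$ is equivalent to the category
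$\mathcal{C}_S$ of triples $\cX=(A^{(0)},M,A^{(\infty)})$. Here $A^{(0)},A^{(\infty)}$
are local objects, with vector bundles $F^{(0)},F^{(\infty)}$, and
$M:F^{(0)}\rat F^{(\infty)}$ is a rational isomorphism, regular outside $S$. We
always understand ``regular'' to apply to both $M$ and $M^{-1}$. We use the fibre
functor $\cX\mapsto F^{(0)}_o$. For $S_0\subset S$, the full subcategory
$\mathcal{C}_{S_0}$ is stable under subobjects, so $\Pi_S\to\Pi_{S_0}$ is onto.

A morphism $\rho$ from a local group to a group $G$ induces a pointed $G$-bundle
$P_\rho$. A \emph{$G$-triple} $(\rho_0,M,\rho_\infty)$ consists of morphisms
$\rho_0:G^{(0)}\to G$ and $\rho_\infty:G^{(\infty)}\to G$, and of a rational
isomorphism $M:P_{\rho_0}\rat P_{\rho_\infty}$ regular outside $S$. It defines a
tensor functor $Rep(G)\to\mathcal{C}_S$, hence a morphism $\phi:\Pi_S\to G$. Every
$\phi$ arises in this way. The triple is unique up to moving the base point of
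$P_{\rho_\infty}$, which conjugates $\rho_\infty$.

For each $a\in E$, choose points $\tilde a^{(0)}\in\cP^{(0)}$ and
$\tilde a^{(\infty)}\in\cP^{(\infty)}$ above $a$, with the same image
$\tilde a\in\cP$. They are arrows from $o$ to $a$ in the local groupoids. For
$a\notin S$, put
$$\Gamma_a(\cX)=(\tilde a^{(\infty)})^{-1}\circ M(a)\circ\tilde a^{(0)}:
F^{(0)}_o\to F^{(\infty)}_o.$$
This is the path of \cite{Sa}, 3.1.2.2, transported to $o$. Given a $G$-triple,
define $m_a\in G$ by $M(\tilde a^{(0)})=\tilde a^{(\infty)}m_a$. Then
\begin{equation}\label{values}
\phi|_{G^{(0)}}=\rho_0,\qquad
\phi(\Gamma_b^{-1}g\Gamma_b)=m_b^{-1}\rho_\infty(g)m_b\quad(g\in G^{(\infty)}),\qquad
\phi(\Gamma_b^{-1}\Gamma_a)=m_b^{-1}m_a.
\end{equation}

\subsubsection*{1.1.3~~~Twisted bundles}

The two projections onto $L$ and the identity of $\cP$ form an $L$-triple. It defines
a retraction $\Pi_S\to L$ of the map $L\subset G^{(0)}\to\Pi_S$. Writing $K_S$ for its
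kernel, we get
$$\Pi_S=K_S\rtimes L.$$
By (\ref{values}), the loops $\Gamma_b^{-1}\Gamma_a$ belong to $K_S$.

An \emph{$L$-group} is an algebraic group $N$ with an algebraic action of $L$. The
group $K_S$ is the projective limit of its $L$-equivariant algebraic quotients. A
\emph{twisted $N$-bundle} is an $(N\rtimes L)$-bundle $P$ with an identification
$P/N=\cP$. Isomorphisms of twisted bundles must induce the identity on $\cP$, and
base points must lie above that of $\cP$. Such objects are pulled back from
$N\rtimes\bar L$, for any algebraic quotient $\bar L$ through which $L$ acts. We
replace $L$ by $\bar L$ whenever we need a group of finite type. If the action is
trivial, twisted bundles are ordinary $N$-bundles.

A \emph{lift} is a morphism $\rho$ from a local group to $N\rtimes L$ which lifts the
projection onto $L$. Then $P_\rho$ is a twisted bundle. The \emph{standard} lift is
the projection onto $L\subset N\rtimes L$, and its bundle is written $P_{st}$.

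An equivariant morphism $\psi:K_S\to N$ amounts to the morphism $kl\mapsto\psi(k)l$
from $\Pi_S$ to $N\rtimes L$. Hence equivariant morphisms correspond, up to the base
point of $P_{\rho_\infty}$, to \emph{normalised triples}. These are the triples in
which $\rho_0,\rho_\infty$ are lifts, $\rho_0$ is the identity on $L$, and $M$ is an
isomorphism of twisted bundles.

\subsection{A lemma on reductive groups}

The next proof adapts to disconnected groups the device by which Got\^o \cite{Go}
writes elements of a compact semi-simple group as commutators.

\head{1.2.1 Lemma}
\emph{Let $G$ be a reductive group with finite centre. Assume that $\pi_0(G)$ is
generated by two commuting elements $\alpha,\beta$. Then $\alpha,\beta$ have
commuting representatives $x,y$ of finite order, which normalise a maximal torus $T$
and have no common non zero fixed vector in $\pi_1(T)$.}

\medskip
Choose a maximal torus $T$ and a Borel subgroup containing it. Then $\pi_0(G)$ is
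identified with the stabiliser of this Borel subgroup in $N_G(T)/T$. Write
$\pi_1(T)\otimes\mathbf{R}=V_z\oplus V_r$, where $V_z$ comes from the centre of
$G^\circ$ and $V_r$ is spanned by the coroots. Let $V$ be the space of
$\beta$-invariants of $V_r$, and $W_\beta$ the centraliser of $\beta$ in the Weyl
group of $G^\circ$.

The sums $v_J$ of the $\beta$-orbits $J$ of simple coroots form a basis of $V$. The
longest element of the Weyl subgroup attached to $J$ lies in $W_\beta$ and acts on $V$
as the reflection along $v_J$. An alternating form on $V$ invariant under this
reflection is killed by contraction with $v_J$. So $W_\beta$ has no non zero invariant
in $\bigwedge^iV$ for $i>0$, and
$$\frac{1}{|W_\beta|}\sum_{w\in W_\beta}\det(1-w\alpha\mid V)
=\sum_i(-1)^i\,\mathrm{tr}\Bigl(\alpha\Bigm|({\textstyle\bigwedge^i}V)^{W_\beta}\Bigr)=1.$$
Therefore some $w\alpha$ fixes no non zero vector of $V$. The commuting elements
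$w\alpha$ and $\beta$ have no common non zero fixed vector in $V_r$. They have none in
$V_z$ either, since the centre of $G$ is finite.

Lift them to $x,y\in N_G(T)$, so that $[x,y]\in T$. Replacing $x,y$ by $tx,t'y$, with
$t,t'\in T$, adds $(1-y)t+(x-1)t'$ to the commutator, in additive notation. This
morphism $T\times T\to T$ is onto, because a representation of a finite group without
invariants has no coinvariants. So we can make $x$ and $y$ commute. The group they
generate then has finite image in $N_G(T)/T$. It meets $T$ in a subgroup fixed by $x$
and $y$, which is finite. Hence it is finite.
\fin

\section{Local theory}

\subsection{The index of a singularity}

Let $N$ be a connected $L$-group, $M:P\rat P'$ a rational isomorphism of twisted
$N$-bundles, and $p\in E$. On a small disc centred at $p$, choose a holomorphic
section of $\cP$ through $\tilde p$, and lift it to sections $s$ of $P$ and $s'$ of
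$P'$. Then $M(s)=s'm$, where $m$ is a map from the punctured disc to $N$, meromorphic
at $p$.

The \emph{index} of $M$ at $p$ is the class in $\pi_1(N)$ of the restriction of $m$ to
a small positive circle. For $N=\Gm$, it is the order of $m$; for $N$ reductive, it is
the familiar invariant labelling the components of the affine grassmannian. It does
not depend on the sections, since the disc is contractible and $N$ is connected. It
vanishes where $M$ is regular, and is additive under composition. It is functorial for
morphisms $N\rtimes L\to N'\rtimes L$ over $L$.

For an equivariant morphism $\psi:K_S\to N$, we write
$\mu(\psi)=(\mu_p(\psi))_{p\in S}$ for the indices of its normalised triple. This
family is finitely supported. Note that $L$ acts on $\pi_1(N)$ through a finite
quotient of $\Delta$.

\subsection{Tori and isogenies}

Let the $L$-group $T$ be a torus. Call a finitely supported family $\mu=(\mu_p)$ in
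$\pi_1(T)$ \emph{balanced} if $\sum_p\langle\chi,\mu_p\rangle=0$ for every
$\Delta$-invariant $\chi\in X^*(T)$.

\head{2.2.1 Lemma}
\emph{(i) For every finitely supported family $(\mu_p)_{p\in E}$ in $\pi_1(T)$, there
is a twisted $T$-bundle $P(\mu)$ with a rational isomorphism $P_{st}\rat P(\mu)$ of
indices $\mu$. This pair is unique up to a unique isomorphism, and the map is regular
outside the support of $\mu$.}

\emph{(ii) Choose a base point in $P(\mu)$. Then $P(\mu)\simeq P_\rho$ for a lift
$\rho:G^{(\infty)}\to T\rtimes L$ if and only if $\mu$ is balanced. This lift is
unique.}

\medskip
A meromorphic germ with values in $T$ is uniquely the product of a holomorphic germ
and a cocharacter evaluated on a local parameter. So $P(\mu)$ exists, and must be
obtained by regluing $P_{st}$ at each $p$ by means of $\mu_p$. This proves (i).

Let $L$ act on $T$ through the finite quotient $\bar\Delta$, corresponding to a
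covering $E'\to E$. On $E'$, our bundle becomes an ordinary $T$-bundle. A character
$\chi$ gives a line bundle $P_\chi$ on $E'$, with a rational section, and
\begin{equation}\label{degree}
\deg P_\chi=\sum_p\sum_{\delta\in\bar\Delta}\langle\delta\chi,\mu_p\rangle.
\end{equation}
The vector bundle attached to a representation of $T\rtimes\bar\Delta$ pulls back to
the sum of the $P_\chi$ over its weights, and every $\chi$ occurs in some
representation. So all these vector bundles are flat if and only if $\mu$ is balanced.
Since $Rep(G^{(\infty)})$ is equivalent to the category of flat bundles, (ii) follows.
\fin

\head{2.2.2 Lemma}
\emph{Let $N'\to N$ be an equivariant isogeny of connected $L$-groups, and
$\rho:G^{(\infty)}\to N\rtimes L$ a lift. Every pointed twisted $N'$-bundle $P'$
inducing $P_\rho$ is isomorphic, over $P_\rho$, to $P_{\rho'}$ for a morphism
$\rho':G^{(\infty)}\to N'\rtimes L$ above $\rho$.}

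\medskip
Write $\mathcal{G}=G^{(\infty)}$ and let $\mathcal{G}'$ be the pullback of
$N'\rtimes L$ by $\rho$. It is an extension of $\mathcal{G}$ by a finite group. By (L1)
and (L2), $\mathcal{G}^\circ$ is prosolvable with maximal torus $D(\Lambda)$. So
$\mathcal{G}'^\circ$ is prosolvable with maximal torus $D(\Lambda')$, where $\Lambda'$
is torsion-free, and the finite kernel of $\mathcal{G}'^\circ\to\mathcal{G}^\circ$ is
$D(\Lambda'/\Lambda)$. As $\Lambda$ is divisible, $\Lambda'=\Lambda$. Thus
$\mathcal{G}'^\circ\simeq\mathcal{G}^\circ$, and
$\mathcal{G}'=\mathcal{G}\times_\Delta\Delta'$ with $\Delta'=\pi_0(\mathcal{G}')$.

Consider the pointed $\mathcal{G}'$-bundle $Q=\cP^{(\infty)}\times_{P_\rho}P'$. It is
the fibre product of $\cP^{(\infty)}$ and $Q/\mathcal{G}'^\circ$ over $\cP/L^\circ$.
Since $\cP/L^\circ$ is the universal profinite covering, the pointed covering
$Q/\mathcal{G}'^\circ$ is induced from it by a section $\Delta\to\Delta'$. This gives a
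section $\mathcal{G}\to\mathcal{G}'$ which induces $Q$ from $\cP^{(\infty)}$. We take
for $\rho'$ its composite with $\mathcal{G}'\to N'\rtimes L$.
\fin

\subsection{Removing singularities of index zero}

The following is a form of the strong approximation theorem (see Harder \cite{Ha}). We
include the classical argument.

\head{2.3.1 Lemma}
\emph{Let $H$ be a semi-simple $L$-group, and let $P,P'$ be twisted $H$-bundles.}

\emph{(i) There is a rational isomorphism $P\rat P'$.}

\emph{(ii) Let $M$ be such an isomorphism, and $S_0$ a finite non empty set outside
which its indices vanish. Then there is a rational isomorphism which has the same
indices as $M$, is regular outside $S_0$, and takes arbitrarily prescribed values at
finitely many points of $E-S_0$.}

\medskip
Let $k$ be the function field of $E$ and $k_a$ its completion at $a$. The automorphisms
of $P$ form a group scheme $\mathcal{H}$ over $E$, locally isomorphic to $H$. The
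isomorphisms $P\to P'$ form an $\mathcal{H}$-torsor, which is trivial over $k$ by
Steinberg's theorem. This is (i).

Let $\tilde{\mathcal{H}}$ be the simply connected covering of $\mathcal{H}$, and
$\mathbf{A}$ the ring of ad\`eles of the affine curve $E-S_0$. We claim that
$\tilde{\mathcal{H}}(k)$ is dense in $\tilde{\mathcal{H}}(\mathbf{A})$. Being
quasi-split over $k$, the group has two opposite Borel subgroups defined over $k$.
Their unipotent radicals $U^\pm$ are affine spaces over $k$, and $k$ is dense in
$\mathbf{A}$ by the Chinese remainder theorem. So the closure of
$\tilde{\mathcal{H}}(k)$ contains $U^\pm(k_a)$ for all $a\notin S_0$. Over $k_a$, the
group is split and simply connected, so these two subgroups generate
$\tilde{\mathcal{H}}(k_a)$. The groups $\tilde{\mathcal{H}}(k_a)$ in turn generate a
dense subgroup, whence the claim.

Consider the set of $g\in\tilde{\mathcal{H}}(\mathbf{A})$ such that $M\circ g$ is
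regular at every $a\notin S_0$ and takes the prescribed values. It is open. To see that
it is not empty, consider the finitely many $a\notin S_0$ where $M$ is singular or a
value is prescribed. At each of them, choose a local holomorphic isomorphism $M_a$ with
the required value. The germ $M^{-1}M_a$ has index zero, so it lifts to some
$g_a\in\tilde{\mathcal{H}}(k_a)$. At the other points take $g_a=1$.

Our set therefore contains some $g\in\tilde{\mathcal{H}}(k)$. All the indices of $g$
vanish, since $\tilde H$ is simply connected. So $M\circ g$ has the required
properties.
\fin

\section{Global theory}

\subsection{The density theorem}

In this section $S$ is finite, and $b\in Y\subset E-S$. The group $\Pi(Y)$ and the loops
$\gamma_a$ were defined in 0.4.

\head{3.1.1 Theorem}
\emph{(i) $\Pi(Y)$ is the free product of $G^{(0)}$, $G^{(\infty)}$ and the free group
on the $\gamma_a$, $a\in Y-\{b\}$.}

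\emph{(ii) It is Zariski-dense in $\Pi_S$ if and only if $Y$ is infinite. No finitely
generated subgroup of $\Pi_S$ is Zariski-dense.}

\emph{(iii) For every algebraic quotient $\phi:\Pi_S\to G$, there is a set $Y$ with
$|Y|\leq\dim G+1$ such that $\phi(\Pi(Y))$ is Zariski-dense in $G$. In every dimension,
there are quotients for which no smaller set will do.}

\medskip
Let $x_r\cdots x_1$ be a non empty reduced word in the free product of the two local
groups and of the infinite cyclic groups on the $\gamma_a$. For each $i$, the factor
containing $x_i$ has a representation $W_i$ of determinant $1$ with a vector $w_i$ such
that $w_i$ and $x_iw_i$ are independent. Indeed, one can take $W\oplus W^\vee\oplus\C$,
where $x_i$ acts non trivially on $W$.

Choose $n$ large and independent vectors $v_0,\dots,v_r\in\C^n$. For each factor, take
the sum of its $W_i$, complete it by a trivial representation, and identify the result
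with $\C^n$ so that $w_i\mapsto v_{i-1}$ and $x_iw_i\mapsto v_i$. This is possible
because consecutive letters belong to different factors. The word now maps $v_0$ to
$v_r$. We have defined morphisms $\rho_0,\rho_\infty$ to $SL_n$ and finitely many
elements $m_a\in SL_n$; put $m_b=1$. As $\pi_1(SL_n)=0$, lemma 2.3.1 gives an
$SL_n$-triple with these data. By (\ref{values}), the word is non trivial in $\Pi_S$.
This proves (i).

Next, let $\phi:\Pi_S\to G$ be onto, and represent it by a triple with $m_b=1$. Let $G_Y$
be the Zariski closure of $\phi(\Pi(Y))$. It contains the images of $\rho_0$ and
$\rho_\infty$, which therefore induce $G_Y$-subbundles $Q_0\subset P_{\rho_0}$ and
$Q_\infty\subset P_{\rho_\infty}$. The condition $m_a\in G_Y$ says that $M$ maps $Q_0$ to
$Q_\infty$ above $a$, so it is Zariski-closed on $E-S$. If it holds everywhere, the triple
comes from a $G_Y$-triple. Hence:
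\begin{equation}\label{closed}
\text{if $m_a\in G_Y$ for infinitely many $a$, then $G_Y=G$.}
\end{equation}
This gives the density of $\Pi(Y)$ for infinite $Y$.

For (iii), it is enough to show that $G_Y=G$ as soon as $\dim G_{Y\cup\{a\}}=\dim G_Y$
for all $a$. On a disc around $b$, take holomorphic sections $s_0,s_\infty$ of
$Q_0,Q_\infty$ through $\tilde b^{(0)},\tilde b^{(\infty)}$, and write
$M(s_0)=s_\infty m$. Then $m(b)=1$ and $m(a)\in G_Ym_aG_Y$. By assumption, each $m(a)$
normalises $G_Y^\circ$ and has finite order in $N_G(G_Y^\circ)/G_Y^\circ$. Take a faithful
representation of this quotient. The characteristic polynomial of $m(a)$ is holomorphic in
$a$ and takes countably many values, so it is constant. The image of $m(a)$ is thus
unipotent and of finite order, hence trivial. So $m_a\in G_Y$ throughout the disc, and
(\ref{closed}) applies.

Finally, choose linearly independent functions $f_1,\dots,f_d\in\mathcal{O}(E-S)$
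vanishing at $b$. With trivial $\rho_0$ and $\rho_\infty$, they define a surjection
$\Pi_S\to\Ga^d$ which kills the local groups. Since a dense subgroup of $\Ga^d$ needs $d$
generators, the remaining assertions follow.
\fin

With the local density theorem of \cite{Sa}, 2.2.3.5, any infinite sequence of distinct
points thus yields a countable Zariski-dense subgroup $\Z^3*\Z^3*F_\infty$ of $\Pi_S$,
where $F_\infty$ is free of countable rank.

\subsection{The reductive quotient}

The non empty set $S$ is again arbitrary.

\head{3.2.1 Proposition: toric quotients}
\emph{The group $K_S$ is connected. For a torus $T$ with an action of $L$, the map
$\psi\mapsto\mu(\psi)$ is a bijection from the equivariant morphisms $K_S\to T$ to the
balanced families indexed by $S$. The morphism $\psi$ is onto if and only if the
$\delta\mu_p(\psi)$, for $\delta\in\Delta$ and $p\in S$, span $\pi_1(T)\otimes\Q$. One has
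$X^*(K_S)\simeq\cD_S$, in such a way that the index at $p$ is $d\mapsto d_p(1)$.}

\medskip
Consider a normalised triple for a finite $L$-group $N$, and take $\bar L$ finite. Then
$\rho_0$ kills the unipotent radical, so it is standard. The rational isomorphism $M$ of
finite unramified coverings extends to $E$, and we may assume that it respects base points.
By (L2), $\rho_\infty$ is standard too, and $M$ is the identity. So $K_S$ has no non trivial
finite equivariant quotient, and is connected.

For a torus $T$, the lift $\rho_0$ is again standard, and the bijection is lemma 2.2.1. To a
family $\mu$, associate the map
$$\chi\longmapsto\bigl(\delta\mapsto\langle\chi,\delta\mu_p\rangle\bigr)_{p\in S}.$$
This identifies balanced families with equivariant homomorphisms $X^*(T)\to\cD_S$,
functorially in $T$. Hence $X^*(K_S)\simeq\cD_S$. Last, $\psi$ is onto if and only if the
displayed map is injective.
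\fin

\head{3.2.2 Proposition: lifting through isogenies}
\emph{Let $N'\to N$ be an equivariant isogeny of connected $L$-groups. An equivariant
morphism $\psi:K_S\to N$ lifts to an equivariant morphism $K_S\to N'$ if and only if all the
$\mu_p(\psi)$ belong to $\pi_1(N')$. The lifted morphism is unique.}

\medskip
Necessity is the functoriality of the index, and uniqueness holds because $K_S$ is connected.
Conversely, let $(\rho_0,M,\rho_\infty)$ be the normalised triple of $\psi$. On the unipotent
radical of $G^{(0)}$, the map $\rho_0$ is an equivariant morphism to $N$. It lifts uniquely,
hence equivariantly, to $N'$. This gives a lift $\rho_0'$ above $\rho_0$ which is the identity
on $L$.

Near each singular point of $M$, choose a section of $P_{\rho_0'}$, with image $s$ in
$P_{\rho_0}$, and write $M(s)=s'm$ as in 2.1. By hypothesis, $m$ lifts to a map $m'$ from the
punctured disc to $N'$. It is meromorphic, since $N'\to N$ is finite. Regluing $P_{\rho_0'}$ by
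these maps gives a twisted $N'$-bundle $P'$ inducing $P_{\rho_\infty}$, and an isomorphism
$M':P_{\rho_0'}\rat P'$ above $M$ which is regular wherever $M$ is. By lemma 2.2.2,
$P'\simeq P_{\rho'_\infty}$. The triple $(\rho_0',M',\rho'_\infty)$ defines the required
morphism.
\fin

\head{3.2.3 Proposition: adjoint quotients}
\emph{Let $H\neq1$ be an adjoint semi-simple $L$-group, and $\mu=(\mu_p)_{p\in S}$ any finitely
supported family in $\pi_1(H)$. There are $\cc$ equivariant surjections $K_S\to H$ with indices
$\mu$ and pairwise distinct kernels.}

\medskip
We may replace $S$ by a finite non empty subset containing the support of $\mu$. Extend $\mu$
by zero to $E$.

\emph{First step: the indices.} Let $\theta:L\to Aut(H)$ be the action. The group
$H\theta(L)\subset Aut(H)$ has identity component $H$, and its group of components is a
quotient of $\Delta$. Lemma 1.2.1 provides a morphism $\theta_1:L\to\Delta\to Aut(H)$,
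congruent to $\theta$ modulo $H$, which normalises a maximal torus $T$ and fixes no non zero
character of $T$. Since $H\rtimes L$ embeds in $Aut(H)\times L$, the formula
$$j(l)=\bigl(\theta_1(l)\theta(l)^{-1}\bigr)\,l$$
defines a homomorphic section $j:L\to H\rtimes L$, which acts on $H$ by $\theta_1$. We thus
obtain an embedding $T\rtimes_{\theta_1}L\to H\rtimes L$ over $L$. Let $P_j$ be the twisted
$H$-bundle induced from $\cP$ by $j$.

By 2.3.1 (i), there is a rational isomorphism $P_{st}\rat P_j$. Let $(\nu_p)_{p\in E}$ be its
indices. Lift $\mu-\nu$ to a finitely supported family in $\pi_1(T)$. This family is balanced,
because there is no non zero invariant character. Apply lemma 2.2.1 and extend the structure
group to $H\rtimes L$. We get a lift $\rho_\infty$ and an isomorphism
$P_j\rat P_{\rho_\infty}$ with indices $\mu-\nu$. The composite $P_{st}\rat P_{\rho_\infty}$ has
indices $\mu$.

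\emph{Second step: the values.} Let $h_1,\dots,h_{n-1}$ generate a Zariski-dense subgroup of
$H$, and let $h_n=h\in H$ be arbitrary. Fix distinct points $b,a_1,\dots,a_n$ of $E-S$. By
2.3.1 (ii), there is an isomorphism $M:P_{st}\rat P_{\rho_\infty}$ with indices $\mu$, regular
outside $S$, such that $m_b=1$ and $m_{a_i}=h_i$. With the standard $\rho_0$, it defines an
equivariant morphism $\psi_h:K_S\to H$ sending $\gamma_{a_i}$ to $h_i$. So $\psi_h$ is onto.
(Interpolating through generators is the method used for the inverse problem in \cite{Et} and
\cite{PS}.)

If $\psi_h$ and $\psi_{h'}$ have the same kernel, they differ by an automorphism of $H$. This
automorphism fixes $h_1,\dots,h_{n-1}$, so it is the identity, and $h=h'$.
\fin

\head{3.2.4 Proposition}
\emph{The maximal proreductive quotient of $\Pi_S$ is isomorphic to $R_S$.}

\medskip
This quotient is $K^{red}\rtimes L$, where $K^{red}$ is the maximal proreductive quotient of
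$K_S$. The adjoint group of the connected group $K^{red}$ is a product of simple groups, which
$L$ permutes with finite orbits. So it is a product $\prod_{i\in I}H_i$ of $L$-simple groups.
Here $I$ is the set of kernels of the equivariant surjections from $K_S$ to $L$-simple groups.

Each $H_i$, with its indices, defines an element of $\mathcal{J}_S$. By 3.2.3, every element of
$\mathcal{J}_S$ occurs at least $\cc$ times. On the other hand, $i$ is determined by the
representation $Lie(H_i)$ of $\Pi_S$, and there are only $\cc$ rational systems. So
$|I|\leq\cc$, and there is an equivariant isomorphism, compatible with indices,
\begin{equation}\label{adjoint}
\prod_{i\in I}H_i\simeq\prod_{(H,\mu)\in\mathcal{J}_S}H^{\cc}.
\end{equation}

Let $B=T\times\prod_{i\in J}H_i$, where $T$ is an equivariant algebraic quotient of $D(\cD_S)$
and $J\subset I$ is finite. The map $K^{red}\to B$ is onto, since a torus and a semi-simple
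group have no non trivial common quotient. By 3.2.1, the $\Delta$-translates of its indices
generate a subgroup of finite index in $\pi_1(B)$. Let $B^\mu\to B$ be the corresponding
isogeny. The action of $L$ lifts to $B^\mu$. By 3.2.2, we obtain equivariant maps
$K^{red}\to B^\mu$. They are onto because $B^\mu$ is connected, and compatible by uniqueness.
Hence we have a surjection
$$K^{red}\longrightarrow\varprojlim_BB^\mu.$$

It is injective. Indeed, let $N$ be an equivariant algebraic quotient of $K^{red}$. Then
$B=N^{ab}\times N^{ad}$ is one of the groups above. The subgroup $\pi_1(N)\subset\pi_1(B)$ is
$\Delta$-stable and contains the indices, so $B^\mu\to B$ factors through $N$. By the uniqueness
in 3.2.2, $K^{red}\to N$ factors through $B^\mu$.

It remains to identify the limit. The universal profinite covering of $B$ is
$$\tilde B=D(X^*(T)\otimes\Q)\times\prod_{i\in J}\tilde H_i.$$
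By 3.2.1 and (\ref{adjoint}), $\tilde N_S$ is the limit of the $\tilde B$, with surjective
transition maps. The loop in $B$ given by the index at $p$ lifts to a path in $\tilde B$ which
ends at the image of $z_p$. So $B^\mu$ is the quotient of $\tilde B$ by the closed subgroup
generated by the images of the $L$-conjugates of the $z_p$. Passing to the limit gives
$K^{red}\rtimes L\simeq R_S$.
\fin

\subsection{The unipotent radical and the structure theorem}

\head{3.3.1 Lemma}
\emph{The functor $H^1(\Pi_S,-)=Ext^1(\underline{1},-)$ is right exact on $\mathcal{C}_S$. Its
value on any non zero object has dimension $\kappa=\max(\aleph_0,|S|)$.}

\medskip
Let $\cX=(A^{(0)},M,A^{(\infty)})$, and let $\Omega(\cX)$ be the space of rational sections of
$F^{(\infty)}$ with poles in $S$. An extension of $\underline{1}$ by $\cX$ consists of two local
extensions and of a rational isomorphism between their vector bundles, regular outside $S$,
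which induces $M$ on the subbundles and the identity on the quotients.

Let $S_0\subset S$ be a finite non empty set containing the singularities of $M$. On the affine
curve $E-S_0$, extensions of vector bundles split. So every pair of local extensions occurs. If
both are split, the isomorphism has the form
$\left(\begin{smallmatrix}M&f\\0&1\end{smallmatrix}\right)$ with $f\in\Omega(\cX)$. The global
extension then splits if and only if $f=s_\infty-Ms_0$ for local invariants $s_0,s_\infty$. We
get a functorial exact sequence
\begin{multline*}
H^0(G^{(0)},A^{(0)})\oplus H^0(G^{(\infty)},A^{(\infty)})\to\Omega(\cX)\to H^1(\Pi_S,\cX)\\
\to H^1(G^{(0)},A^{(0)})\oplus H^1(G^{(\infty)},A^{(\infty)})\to0.
\end{multline*}
The functor $\Omega$ is exact, being a direct limit of functors of sections on affine curves. Its
values on non zero objects have dimension $\kappa$. Both assertions now follow from (L3).
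\fin

\head{3.3.2 Theorem: the global Galois group}
\emph{For every non empty $S\subset E$, one has $\Pi_S\simeq\cU(R_S,\kappa)\rtimes R_S$.}

\medskip
By 3.2.4, we can write $\Pi_S=U\rtimes R_S$, with $U$ prounipotent. The rest is a standard
cohomological argument. Let $V$ be a finite dimensional representation of $\Pi_S$. It embeds in an
injective representation, which is a union of finite dimensional ones. So each class in
$H^2(\Pi_S,V)$ dies in some finite dimensional $V'\supset V$, and comes from $H^1(\Pi_S,V'/V)$. By
right exactness, the class is zero.

For a representation $V$ of the proreductive group $R_S$, one has
$$H^i(\Pi_S,V)=\bigl(H^i(U,\C)\otimes V\bigr)^{R_S}.$$
Hence $H^2(U,\C)=0$, and $U$ is free. Moreover, by 3.3.1, every irreducible representation has
multiplicity $\kappa$ in $H^1(U,\C)$. Dually, $U^{ab}\simeq\prod_VV^\kappa$.

Choose a continuous $R_S$-equivariant section of $Lie(U)\to U^{ab}$. It defines an equivariant
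morphism $f:\cU(R_S,\kappa)\to U$ which is bijective on abelianisations, hence onto. Since $U$ is
free, $f$ has a homomorphic section. This section is onto on abelianisations, hence onto. So $f$ is
an isomorphism.
\fin

\head{3.3.3 Corollary}
\emph{The groups attached to $(q,S)$ and $(q',S')$ are isomorphic if and only if $|S|=|S'|$.}

\medskip
The model of 0.3 involves only the set $S$ and the abstract group $E\simeq(\mathbf{R}/\Z)^2$.
Conversely, by 3.2.1,
\begin{equation}\label{characters}
\pi_0(\Pi_S)=\Delta,\qquad X^*(\Pi_S^\circ)=\cD_S\oplus X^*(L^\circ).
\end{equation}
So each non trivial character of $\Delta$ has multiplicity exactly $|S|$ in
$X^*(\Pi_S^\circ)\otimes\C$.
\fin

\subsection{The inverse problem}

\head{3.4.1 Theorem}
\emph{A linear algebraic group $G$ is the Galois group of an object of $\mathcal{E}_{f,S}$ if and
only if:}
\begin{itemize}
\item[\emph{(a)}] \emph{$G$ contains two commuting elements whose classes generate $\pi_0(G)$;}
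\item[\emph{(b)}] \emph{each non trivial character of $\pi_0(G)$ has multiplicity at most $|S|$ in
$X^*(G^\circ)\otimes\C$.}
\end{itemize}

We must find the algebraic quotients of $\Pi_S$. They satisfy (a), because the commutative subgroup
$L$ maps onto $\pi_0(\Pi_S)\simeq\hat\Z^2$. They satisfy (b) by (\ref{characters}).

Conversely, assume (a) and (b), and take a Levi decomposition $G=U_G\rtimes G_r$. The conditions
pass to the quotient $G_r$. Given a surjection $R_S\to G_r$, the representation $Lie(U_G)$ is a
quotient of $\prod_VV^\kappa$, and 3.3.2 gives a surjection $\Pi_S\to G$. So we may assume that $G$
is reductive. Let $Z$ be the identity component of its centre. We first show:
\begin{equation}\label{rho}
\text{there is a morphism $\theta:L\to G$ whose image contains $Z$ and meets every component.}
\end{equation}
The elements in (a) lie in a commutative algebraic subgroup, whose identity component is divisible.
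So they can be taken of finite order, and then define a morphism $\Delta\to G$. Since $E_{tors}$ is
divisible, $L\simeq\Delta\times D(E/E_{tors})$. The second factor maps onto any torus, and we map it
onto $Z$. This proves (\ref{rho}).

Let $N$ be the identity component of the common kernel of the $\pi_0(G)$-invariant characters of
$G^\circ$. It is normal in $G$, hence an $L$-group through $\theta$. One has $G^\circ=NZ$, so
$G=N\theta(L)$. The space $X^*(N)\otimes\C$ is the sum of the non trivial isotypic components of
$X^*(G^\circ)\otimes\C$. As $\Q[\pi_0(G)]$ is a product of fields, (b) says that
$\pi_1(N)\otimes\Q$ can be generated over it by at most $|S|$ elements. Choose a finitely supported
generating family $(\mu_p)_{p\in S}$ in $\pi_1(N)$.

Its image in $\pi_1(N^{ab})$ is balanced, since $N$ has no non zero invariant character. By 3.2.1 and
3.2.3, there is an equivariant surjection $K_S\to N^{ab}\times N^{ad}$ with indices $\mu$. By 3.2.2,
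it lifts to a surjection onto $N$. The composite $\Pi_S\to N\rtimes L\to G$ is onto.
\fin

\head{3.4.2 Examples}
For every $q$, every connected group is the Galois group of a fuchsian system with a single,
arbitrarily chosen, singular spiral. The group $\Gm^s\rtimes\{\pm1\}$, where $-1$ acts by inversion,
requires exactly $s$ spirals.

\section{Additional results}

\subsection{Regular equations}

Let $S$ be finite and non empty, $X=E-S$ and $b\in X$. Let $\Pi_S^{reg}$ be the Galois group of the
objects of $\mathcal{C}_S$ whose two local components are trivial. Put
$\cD^{reg}=\mathcal{O}(X)^*/\C^*$, and consider the group
$$D(\cD^{reg}\otimes\Q)\times\prod_{(H,\mu)}\tilde H^{\cc}.$$
Here $(H,\mu)$ runs through the isomorphism classes of simple adjoint groups $H$ equipped with a
homomorphism $\mu:H_1(X,\Z)\to\pi_1(H)$. A cycle $\lambda\in H_1(X,\Z)\simeq\Z^{|S|+1}$ defines a
central element $z_\lambda$, with components $u\otimes t\mapsto\exp(t\int_\lambda du/u)$ and
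$\mu(\lambda)$. Let $R^{reg}_S$ be the quotient by the closed subgroup generated by the $z_\lambda$.

\head{4.1.1 Theorem}
\emph{One has $\Pi_S^{reg}\simeq\cU(R_S^{reg},\aleph_0)\rtimes R_S^{reg}$.}

\medskip
By 1.1.2, the morphisms $\Pi_S^{reg}\to G$ are the regular maps $f:X\to G$ with $f(b)=1$. So
$\Pi_S^{reg}$ is connected, with character group $\cD^{reg}$. The role of the indices is played by
$f_*:H_1(X,\Z)\to\pi_1(G)$. We check the analogues of 3.2.1--3.2.3.

If $G$ is a toric quotient, the image of $f_*$ has finite index. Indeed, a unit of $\mathcal{O}(X)$
whose winding numbers all vanish has trivial divisor, so is constant. Next, $f$ lifts through an
isogeny $G'\to G$ if and only if $f_*$ takes its values in $\pi_1(G')$.

Last, every pair $(H,\mu)$ occurs. The homomorphism $\mu$ defines a covering $X'\to X$ whose group is
the centre of $\tilde H$. The induced $\tilde H$-bundle is generically trivial, so it extends to $E$.
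By 2.3.1, it is trivial on $X$. A trivialisation gives an equivariant map $X'\to\tilde H$, which
descends to $f:X\to H$ with $f_*=\mu$. Again by 2.3.1, we can multiply $f$ by maps $X\to\tilde H$ with
finitely many prescribed values. As in the second step of 3.2.3, this gives $\cc$ surjections with
distinct kernels.

The proof of 3.2.4, with $L$ omitted, now identifies the reductive quotient with $R_S^{reg}$. For an
object of rank $n$ with connection matrix $M$, the computation of 3.3.1 gives
$H^1=\mathcal{O}(X)^n/(\C^n+M\C^n)$. This is right exact, and has dimension $\aleph_0$ if $n>0$. We
conclude as in 3.3.2.
\fin

The abelianisation is $D(\cD^{reg})\times\Ga^{\aleph_0}$, which is isomorphic to the group of
\cite{Sa}, 3.3.2.3.

\subsection{Extension to irregular equations}

Let $\zeta\in D(\Q)$ be the element $t\mapsto e^{2i\pi t}$. Let $L'$ be the central extension of
$\Delta=\hat\Z^2$ by $D(\Q)\times D(E/E_{tors})$ in which each factor $\hat\Z$ lifts to a subgroup, the
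two generators having commutator $\zeta$. Define $\cD'_S$ like $\cD_S$, but without the condition on
the integrals. Let $R'_S$ be given by the construction of 0.3, applied to $L'$ and $\cD'_S$.

\head{4.2.1 Theorem}
\emph{Let $S\subset E$ be non empty. The Galois group of $\mathcal{E}_S$ is isomorphic to
$$\cU(R'_S,\kappa)\rtimes R'_S,\qquad\kappa=\max(\aleph_0,|S|).$$
Its algebraic quotients are the groups $G$ such that $\pi_0(G)$ is abelian with at most two generators
and condition (b) of 3.4.1 holds. Theorem 3.1.1 (for finite $S$, with the irregular local groups) and
corollary 3.3.3 remain true.}

\medskip
We verify the setting of 1.1, then supply the replacements for 2.2.1 (ii) and for (\ref{rho}).

\emph{Connection triples.} (For integral slopes, compare \cite{RS}, section 4.) The local categories now
consist of all systems over $\C(\{z\})$ and over $\C(\{1/z\})$. A system $A$ over $\C(\{z\})$ defines a
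vector bundle $F^{(0)}$ on $E$: the quotient of the trivial bundle on a small punctured disc by
$(z,v)\sim(qz,A(z)v)$. This is an exact faithful tensor functor, and there is a similar one at $\infty$.

If $A$ is rational, the functional equation extends the trivialisation near $0$ to a meromorphic
trivialisation of the pullback of $F^{(0)}$ to $\C^*$. It is regular outside the $q$-spirals through the
singularities of $A$. The same holds for $F^{(\infty)}$, and comparing the two trivialisations gives
$M:F^{(0)}\rat F^{(\infty)}$. The resulting functor from $\mathcal{E}_S$ to triples is fully faithful,
because a morphism of triples is a matrix meromorphic on $\mathbf{P}^1$.

Conversely, start from a triple. The pullbacks of $F^{(0)}$ and $F^{(\infty)}$ extend, by their
trivialisations, across $0$ and $\infty$ respectively. Glue them by $M$ along a circle avoiding its
singularities. We get a vector bundle $\mathcal{V}$ on $\mathbf{P}^1$ with a meromorphic isomorphism
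$\mathcal{V}\rat\sigma_q^*\mathcal{V}$, regular at the points of $\C^*$ which are not above $S$. In an
algebraic trivialisation of $\mathcal{V}$ over $\C^*$, its matrix is an object of $\mathcal{E}_S$ with the
given triple.

\emph{The local groups.} Van der Put and Reversat \cite{PR} (sections 1 and 2) prove the following, for
arbitrary slopes. The functor above is a bijection between the classes of simple local objects and those of
indecomposable bundles of coprime rank and degree, that is, of stable bundles. The slope of the bundle is
that of the object, up to a sign convention, and slopes add under tensor products.

So, at both $0$ and $\infty$, the semi-simple objects form the tensor category of $\Q$-graded bundles whose
component of weight $t$ is polystable of slope $t$. Calling $L$ its Galois group, we have (L1). Moreover,
$H^1$ of a local system $A$ is the cokernel of $\sigma_q-A$. It is right exact, and finite dimensional by
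the index theorem (see \cite{RSZ}). This is (L3).

The group $L$ is computed in \cite{PR}; we recover the form that we need. The grading gives a central
extension
$$1\to D(\Q)\to L\to D(E)\to1.$$
Hence $\pi_0(L)$ and $\cP/L^\circ$ are the same as before. The group $L^\circ$ is connected, proreductive
and solvable, so it is a protorus. Its character group is an extension of $\Q$ by $E/E_{tors}$, hence a
$\Q$-vector space. On it, $\Delta$ acts unipotently and with finite orbits, hence trivially. This is (L2).

The preimage in $L$ of each factor $\hat\Z$ of $\Delta$ is commutative, so diagonalisable. It splits, since
$\Q/\Z$ is divisible. The commutator of the two lifted generators is some $\zeta_1\in D(\Q)$. An irreducible
representation of weight $t$ has as dimension the order of $\zeta_1(t)$. On the other hand, the rank of a
stable bundle of slope $t$ is the denominator of $t$. So $\zeta_1$ is an isomorphism from $\Q/\Z$ to the roots
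of unity. Changing one generator by a unit of $\hat\Z$, we get $\zeta_1=\zeta$. Thus $L\simeq L'$, which is
independent of $q$.

\emph{Tori.} Assertion 2.2.1 (ii) becomes: \emph{for every $\mu$, the pointed bundle $P(\mu)$ comes from a
unique lift $\rho$.} Indeed, by (\ref{degree}), the formula
$\langle\chi,\nu\rangle=\deg P_\chi/|\bar\Delta|$ defines a $\Delta$-invariant rational cocharacter $\nu$ of
$T$. It grades the representations of $T\rtimes\bar\Delta$. The bundle attached to a component of weight $t$ is
polystable of slope $t$, since its pullback to $E'$ is a sum of line bundles of degree $t|\bar\Delta|$. We
obtain a tensor functor to $Rep(L)$, hence a lift $\rho$.

Any other lift with the same bundle kills the unipotent radical, and restricts on $D(\Q)$ to an invariant
rational cocharacter. Computing the slope of the representation induced from $\chi$ shows that this cocharacter
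is $\nu$. So the grading, and with it the lift, is unique. It follows that chapter 3 applies with every family
counted as balanced, that is, with $\cD'_S$ in place of $\cD_S$. This proves the structure theorem, 3.1.1 and
3.3.3.

\emph{The inverse problem.} Necessity follows from (\ref{characters}). In the proof of sufficiency in 3.4.1,
condition (a) served only to obtain (\ref{rho}). So let $G$ be reductive, with $\pi_0(G)$ generated by two
commuting elements. By complete reducibility of $Lie(G)$, the group $G/Z$ has finite centre. Lemma 1.2.1 gives
two commuting elements of finite order in $G/Z$ which generate $\pi_0(G)$. Since $Z$ is central and divisible,
they lift to elements $x,y\in G$ of finite order.

The commutator $[x,y]$ is a torsion point of the torus $Z$, so it is the image of $\zeta$ under a morphism
$D(\Q)\to Z$. Together with $x$, $y$ and a surjection $D(E/E_{tors})\to Z$, this defines the morphism $L'\to G$
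required in (\ref{rho}).
\fin

Taking $S=E$, we obtain:

\head{4.2.2 Corollary}
\emph{The absolute Galois group of the difference field $(\C(z),\sigma_q)$ is $\cU(R'_E,\cc)\rtimes R'_E$. Up to
isomorphism, it is the same for all $q$ with $|q|>1$. A linear algebraic group $G$ is the Galois group of a
rational $q$-difference system if and only if $\pi_0(G)$ is abelian with at most two generators.}
\fin

\end{document}
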